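\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ouralg}{\textsc{TrackInsert}\xspace}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{COST}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lst}{\operatorname{list}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}

\title{Online TSP by Insertion on General Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Points of a metric space arrive one at a time, and each must be inserted into a traveling salesman tour without changing the order of the earlier points. Rosenkrantz, Stearns and Lewis showed in 1977 that inserting each of $n$ points at its cheapest position is $O(\log n)$-competitive.

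Whether any online rule does asymptotically better has remained open, as Azar, Panigrahi and Vardi recently pointed out. We give a simple deterministic algorithm that is $O(1)$-competitive on every metric space.
\end{abstract}

\section{Introduction}

One of the oldest ways to build a traveling salesman tour is by insertion: take the points one at a time and splice each of them between two consecutive points of the current tour. In the online problem, an adversary chooses the points and the order in which they arrive. The algorithm chooses only where each point goes, and it may never reorder points that it has already placed. Its tour is compared with the shortest tour through the same points.

The problem also has an array version, called online metric TSP, which grew out of online sorting~\cite{AamandABK23,AbrahamsenBBKK24}. There, each of $n$ points must be written irrevocably into a free cell of an array of size $m$, and the cost is the total distance between points in consecutive occupied cells. For $m=n$ the competitive ratio is $\Theta(\sqrt n)$~\cite{AamandABK23,Bertram25}. Azar, Panigrahi and Vardi~\cite{AzarPV26} obtained the ratio $O(\log^3 n/\delta)$ for $m=(1+\delta)n$, and showed that a deterministic algorithm needs $m\ge n^{1+\Omega(1)}$ to achieve a constant ratio. An array of size $2^n$ accommodates every sequence of insertions. The insertion problem is therefore the array problem with unlimited space, up to a factor of $2$ for the difference between paths and tours.

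The best upper bound for the insertion problem goes back to Rosenkrantz, Stearns and Lewis~\cite{RosenkrantzSL77}, who proved that the cheapest position is $(\lceil\log_2 n\rceil+1)$-competitive. That rule has ratio $\Omega(\log n/\log\log n)$ even in the Euclidean plane~\cite{BafnaKP94,Azar94}. One can instead traverse an online spanning tree, but online trees have ratio $\Theta(\log n)$ as well~\cite{ImaseW91}.

In their closing remarks, the authors of~\cite{AzarPV26} record that improving on $O(\log n)$ is open even with unlimited space. We settle this question.

\begin{theorem}\label{thm:main}
There is a deterministic $O(1)$-competitive algorithm for online TSP by insertion on general metric spaces.
\end{theorem}

The algorithm needs no knowledge of $n$ or of the metric space, and it spends $O(n)$ time per point. The constant in our analysis is very large, and we have not tried to optimize it.

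\subsection*{Additional Related Work}

Constant ratios were known when earlier decisions can be revised. Megow, Skutella, Verschae and Wiese~\cite{MegowSVW16} maintain near-optimal spanning trees and constant-competitive tours with a constant amortized number of edge changes per arrival. Gu, Gupta and Kumar~\cite{GuGK16} maintain a constant-competitive tree with a single edge swap per arrival. Such changes may reorder old points in the tour. Our algorithm maintains a constant-competitive tree in which each new point either becomes a leaf or subdivides one edge (Claim~\ref{cl:cost}). At the other extreme, if one order of the whole space must be fixed in advance, the ratio is $\Omega(\log n)$~\cite{GorodezkyKSS10}.

Our analysis owes much to geometric measure theory. The principle that a curve of finite length is nearly straight at most places and scales underlies Jones's traveling salesman theorem~\cite{Jones90} and its extensions to Hilbert, Banach and metric spaces~\cite{Schul07,BadgerM23,DavidS21}. Covering a set by Lipschitz graphs, and starting a new graph where the old one fails, is the idea behind the corona decompositions of David and Semmes~\cite{DavidS93}. Charging to the decrease in the total diameter of a family of clusters is familiar from the analysis of light spanners~\cite{BorradaileLW19}. Those constructions see the whole set in advance. We prove the versions that we need from scratch.

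\section{Preliminaries}

Let $x_1,\dots,x_n$ be the points in order of arrival, where $n\ge2$, and let $d$ be the metric. When a point arrives, the algorithm learns its distances to the earlier points and inserts it into a list. We write $\cost$ for the length of the closed tour that follows the final list, and $\OPT$ for the length of a shortest closed tour through all points. An algorithm is $\rho$-competitive if $\cost\le\rho\cdot\OPT$ on every input. We assume that the points are distinct, since a repeated point can be kept directly behind its first copy at no cost.

We write $B(z,u)$ for the closed ball of radius $u$ around $z$, and $|A|$ for the \emph{diameter} of a set $A$. The distance between two sets is the infimum of the distances between their points.

\paragraph{Bridges and tripods.} We borrow two terms from Coester and Poon~\cite{CoesterP26}. A \emph{bridge} between two points is a geodesic joining them, possibly through virtual points. The \emph{tripod} of three points is the star with three legs that realizes their pairwise distances. Inserting $z$ between $u$ and $v$ costs $d(u,z)+d(z,v)-d(u,v)$, which is twice the leg of $z$ in the tripod of $u,v,z$. In particular, the insertion is free if $z$ lies on \emph{some} bridge between $u$ and $v$.

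Virtual points occur only in our analysis. There we embed the input isometrically in $\ell_\infty^n$ by $x\mapsto(d(x,x_i))_{i\le n}$, and use line segments as bridges.

\begin{lemma}\label{lem:cover}
\begin{enumerate}[(i)]
\item Suppose that finitely many sets cover a continuous path from $y$ to a point at distance at least $u$ from $y$. Then the sets that meet $B(y,u)$ have total diameter at least $u$.
\item Every finite family of balls has a pairwise disjoint subfamily such that each ball of the family lies in some ball of the subfamily enlarged by a factor of $3$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the function $d(y,\cdot)$ takes every value in $[0,u]$ on the path, and it maps a set $A$ into an interval of length $|A|$. Part (ii) is Vitali's lemma: scan the balls by decreasing radius, and keep each ball that is disjoint from those kept so far.
\end{proof}

\section{An Algorithm for Online TSP on General Metrics}

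We call our algorithm \ouralg. We owe the view of a bridge as uncommitted to the $3$-taxi algorithm of~\cite{CoesterP26}. That algorithm gives each passive taxi an interval of responsibility on a bridge, but it never decides where in the space the bridge runs. It stores only lengths, and lays the intervals out afresh on the tripod formed with each new request. This allows a method designed for the line to work on general metrics. Our intervals are similarly uncommitted, and serve as the pieces from which a tour is assembled. The potential function of~\cite{CoesterP26} does not carry over, and we use no result of that paper.

\subsection{Overview}

The algorithm groups the points into \emph{tracks}. A track is opened by a point $p$, its \emph{center}, and it is attached to the nearest earlier point $a$, its \emph{anchor}. Let $r=d(a,p)$. We think of the track as the interval of positions $[0.9r,1.1r]$ on a bridge that starts at $a$ and passes through $p$. The position of a point $z$ is simply $d(a,z)$.

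The track is responsible for the ball $B(p,r/10)$. It accepts a point of this ball if the distance from that point to each current member is at most twice the difference of their positions. Members are visited in order of position, so the track costs $O(r)$ however many points it receives. A point that no track accepts opens a track of its own.

\subsection{Intuition}

If every point opened a track, we would be building the greedy online tree. That tree loses a logarithmic factor even when all points lie on one geodesic, because it pays for the same stretch again at every scale. No online tree can avoid this in general, since it must commit to a route before the points on the route are known~\cite{ImaseW91}. A track makes no such commitment. When the input lies on a geodesic, a track accepts all later points in its ball, so each stretch is paid for only once.

In general, the optimal tour bends, branches and runs close to itself, and tracks reject points. There are two regimes. At places and scales where the tour is far from straight, it is noticeably longer when viewed finely than when viewed coarsely. These differences telescope over the scales, so they can pay for the tracks opened there.

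In the other regime, the tour near a track is almost a bridge from its anchor. The position then increases at almost unit speed along the tour. The track can still reject points, at arbitrarily small scales, but only near places where the position increases too slowly. Those places make up a small fraction of the track. Successive generations of tracks therefore decay geometrically in total size. For this argument it matters that a track keeps the same position function forever.

\subsection{Algorithm Description}

A track $F$ has a center $p_F$, an anchor $a_F$ and a set of members, which includes $p_F$. Its \emph{size} is $r_F=d(a_F,p_F)$, its \emph{domain} is $B(p_F,r_F/10)$, and its position function is $g_F(z)=d(a_F,z)$. The track \emph{accepts} a point $z$ if $z$ lies in its domain and
\begin{equation}\label{eq:accept}
d(z,q)\le 2\,|g_F(z)-g_F(q)|\qquad\text{for every current member $q$ of $F$.}
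\end{equation}
In particular, the members of a track have distinct positions.

The tracks determine the list as follows. For a point $z$, the sequence $\lst(z)$ starts with $z$. Then, for each track anchored at $z$, from the youngest to the oldest, it continues with $\lst(q_1),\dots,\lst(q_m)$, where $q_1,\dots,q_m$ are the members of that track by increasing position. This recursion ends because members arrive after their anchor. Algorithm~\ref{alg:main} gives the pseudocode, and Appendix~\ref{sec:example} gives an example.

\begin{algorithm}
\caption{\ouralg}\label{alg:main}
\begin{algorithmic}[1]
\State start with the point $x_1$ and no tracks
\For{each further point $z$}
    \If{some track accepts $z$}
        \State make $z$ a member of one such track, chosen arbitrarily
    \Else
        \State $a\gets$ an earlier point nearest to $z$
        \State open a track with center $z$, anchor $a$ and sole member $z$
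    \EndIf
    \State the current list is $\lst(x_1)$
\EndFor
\end{algorithmic}
\end{algorithm}

Let $H$ be the graph that contains, for each track $F$, the path $a_F,q_1,\dots,q_m$ through its members by increasing position.

\begin{claim}\label{cl:cost}
Each arrival changes the list only by inserting the new point. The graph $H$ is a spanning tree, and each arrival either adds a leaf to it or subdivides one of its edges. The weight of $H$ is at most $1.4\sum_F r_F$, and $\cost\le 2.8\sum_F r_F$.
\end{claim}
\begin{proof}
No track is anchored at a point $z$ that has just arrived, so $\lst(z)$ consists of $z$ alone. Its arrival changes neither the order of the old members of any track nor the order of the old tracks at any anchor. This proves the first statement. If $z$ has the largest position in its track, it becomes a leaf of $H$. Otherwise it subdivides an edge of the path of its track.

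The first edge of the path of $F$ has length $g_F(q_1)\le g_F(p_F)=r_F$. All positions lie within $r_F/10$ of $r_F$, so by~\eqref{eq:accept} the other edges have total length at most $2r_F/5$. Finally, the list is a preorder of $H$ rooted at $x_1$: at each point, visit the tracks anchored there before the next member of its own track. Hence $\cost$ is at most twice the weight of $H$.
\end{proof}

The rest of the proof uses only the following property of the algorithm.

\begin{claim}\label{cl:conflict}
Let $F$ be a track older than $F'$. Then $r_{F'}\le d(p_F,p_{F'})$. If $p_{F'}$ lies in the domain of $F$, then there is an input point $q$ in that domain such that $D=d(p_{F'},q)$ satisfies
\[
r_{F'}\le D\le r_F/5\qquad\text{and}\qquad |g_F(p_{F'})-g_F(q)|<D/2 .
\]
\end{claim}
\begin{proof}
The size $r_{F'}$ is the distance from $p_{F'}$ to the nearest earlier point, which gives the first statement. For the second, $F$ did not accept $p_{F'}$, so some earlier member $q$ violated~\eqref{eq:accept}. We have $D\ge r_{F'}$ because $q$ is earlier, and $D\le r_F/5$ because both points lie in the domain.
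\end{proof}

\subsection{Analysis}\label{sec:analysis}

By Claim~\ref{cl:cost}, it suffices to show that $\sum_F r_F=O(\OPT)$. Write $L=\OPT$. Let $\gamma$ be a closed curve of length $L$ that joins consecutive points of an optimal tour by bridges. If $\gamma$ passes through a location more than once, a ``point of $\gamma$'' means one particular visit. For each input point we fix one visit.

Throughout, $\eps=10^{-8}$, and the $O(\cdot)$ notation hides factors that depend on $\eps$. The \emph{scale} of a track $F$ is the power of two $t_F$ with
\[
r_F/200<t_F\le r_F/100 .
\]
Let $t_{\min}$ and $t_{\max}$ be the smallest and the largest $t_F$. By a \emph{scale} we mean any power of two in $[t_{\min},t_{\max}]$. For a scale $t$, we put $R_t=1000t$.

\paragraph{Parts and clusters.} We first define a way to measure $\gamma$ at a given resolution. Cut $\gamma$ into finitely many closed arcs of length at most $\eps t_{\min}$. These arcs are the initial \emph{parts}, and later parts are formed by merging earlier ones. Formally, a part is a collection of arcs. When we speak of distances, diameters or intersections, we identify it with the union of those arcs.

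The \emph{weight} of a family $\cQ$ of parts is $\mu(\cQ)=\sum_{A\in\cQ}|A|$. The family is \emph{heavy} if
\[
\mu(\cQ)>(1+\eps)\,\Bigl|\bigcup\cQ\Bigr| .
\]
While there is a heavy family of current parts, choose one whose union has the smallest diameter, and merge it into a single part. A part created in this way is called a \emph{cluster}. It need not be connected. A heavy family has at least two parts, so the process ends.

Clusters are created in order of non-decreasing diameter. Indeed, a family that is heavy just after the creation of $C$ either contains $C$ or was already available when $C$ was chosen. For real $u\ge\eps t_{\min}$, let $\cP_u$ be the family of current parts once all clusters of diameter at most $u$ have been created. Each part belongs to $\cP_u$ for an interval of values of $u$.

\begin{lemma}\label{lem:parts}
\begin{enumerate}[(i)]
\item Each part of $\cP_u$ has diameter at most $u$, and no subfamily of $\cP_u$ whose union has diameter at most $u$ is heavy. In particular, the parts of $\cP_u$ contained in a ball of radius $v\le u/2$ weigh at most $3v$.
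\item The clusters have total diameter at most $L/\eps$. All parts that ever exist have total diameter at most $2L/\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the order in which we merge. For (ii), the weight of the current parts is initially at most $L$, and creating a cluster $C$ lowers it by more than $\eps|C|$.
\end{proof}

\paragraph{Corners and disturbed parts.} Fix a scale $t$ and a point $z$ of $\gamma$. If $\gamma$ contains a point at distance at least $R_t$ from $z$, let $J_t(z)$ be the arc obtained by following $\gamma$ from $z$ in both directions until the distance from $z$ first equals $R_t$. We call $z$ a \emph{corner at scale $t$} if $J_t(z)$ does not exist, or if its two ends are at distance at most $(2-\eps)R_t$.

A part $A\in\cP_t$ is \emph{disturbed at scale $t$} if it is within distance $2R_t$ of
\begin{itemize}
\item a corner at scale $t$, or
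\item a cluster whose diameter lies in $(\eps t,\,t/\eps]$.
\end{itemize}

\paragraph{Supports.} The \emph{support} $\cW(F)$ of a track $F$ is the family of parts of $\cP_{t_F}$ that meet $B(p_F,t_F)$. Since $\gamma$ joins $p_F$ to $a_F$, Lemma~\ref{lem:cover}(i) gives
\begin{equation}\label{eq:support}
\mu(\cW(F))\ge t_F .
\end{equation}

\begin{lemma}\label{lem:chain}
Suppose that $F$ is older than $F'$ and that their supports share a part. Then $p_{F'}$ lies in the domain of $F$, and $t_{F'}<t_F$.
\end{lemma}
\begin{proof}
The shared part has diameter at most $t_F$, so $d(p_F,p_{F'})\le 2t_F+t_{F'}$. By Claim~\ref{cl:conflict}, we have $t_{F'}\le r_{F'}/100\le d(p_F,p_{F'})/100$. Together these give $d(p_F,p_{F'})<3t_F\le r_F/10$, and then $t_{F'}<3t_F/100$.
\end{proof}

For a part $A$, list the tracks whose support contains $A$ from the oldest to the youngest. By Lemma~\ref{lem:chain}, their scales strictly decrease. Let $F$ and $F'$ be consecutive in this list, with $F$ the older one. Then $A\in\cP_t$ for every scale $t\in[t_{F'},t_F]$. If $A$ is undisturbed at all of these scales, we say that $F$ \emph{passes $A$ on} to $F'$. A pair $(F',A)$ with $A\in\cW(F')$ is \emph{fresh} if no track passes $A$ on to $F'$.

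The two regimes described earlier correspond to the following two claims.

\begin{claim}\label{cl:fresh}
The sum of $|A|$ over all fresh pairs $(F,A)$ is $O(L)$.
\end{claim}

\begin{claim}\label{cl:pass}
The parts that a track $F$ passes on weigh at most $t_F/2$.
\end{claim}

We prove Claim~\ref{cl:fresh} in Section~\ref{sec:disturbed} and Claim~\ref{cl:pass} in Section~\ref{sec:undisturbed}, and then combine them.

\subsubsection{Disturbed Scales}\label{sec:disturbed}

We begin by counting corners. For each scale $t$, let $Z_t$ be a maximal set of corners at scale $t$ whose pairwise distances exceed $2R_t$, and let $n_t$ be its cardinality.

\begin{lemma}\label{lem:corners}
We have $\sum_t t\,n_t=O(L)$.
\end{lemma}
\begin{proof}
If $|\gamma|\le2R_t$, then $n_t\le1$. Such scales contribute at most $2t_{\max}\le L$ in total. At every other scale, $J_t(z)$ exists for all $z$.

For $u>0$, consider the partitions of $\gamma$ into finitely many arcs of diameter at most $u$. Let $M(u)$ be the infimum, over these partitions, of the sum of the distances between consecutive breakpoints. The function $M$ is non-increasing and takes values in $[0,L]$.

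Fix a scale $t$ with $|\gamma|>2R_t$, write $R=R_t$ and $u=\eps R/12$, and take any partition into arcs of diameter at most $u$. For $z\in Z_t$, let $b$ and $b'$ be the first and last breakpoints on $J_t(z)$. They are within distance $u$ of the respective ends of $J_t(z)$, and some breakpoint between them is within distance $u$ of $z$. The polygon from $b$ to $b'$ through the breakpoints of $J_t(z)$ therefore has length at least $2R-4u$. Since $z$ is a corner, $d(b,b')\le(2-\eps)R+2u$. Deleting the breakpoints strictly between $b$ and $b'$ thus saves at least $\eps R-6u=\eps R/2$, and it creates an arc of diameter at most $2R$.

The arcs $J_t(z)$ for $z\in Z_t$ lie in disjoint balls, so we can make all of these deletions together. Hence
\[
n_t\cdot\eps R_t/2\le M(\eps R_t/12)-M(2R_t).
\]
The two arguments of $M$ differ by a factor of $24/\eps$, and $t$ ranges over powers of two. The right-hand sides therefore sum to at most $\lceil\log_2(24/\eps)\rceil\cdot L$.
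\end{proof}

\begin{lemma}\label{lem:disturbed}
Let $N(A)$ be the number of scales at which the part $A$ is disturbed. Then $\sum_A N(A)\,|A|=O(L)$.
\end{lemma}
\begin{proof}
Consider a part $A\in\cP_t$ that is disturbed at scale $t$. We distinguish whether or not $A$ still belongs to $\cP_{4t/\eps}$.

If it does not, then the cluster into which $A$ was merged has diameter in $(t,4t/\eps]$. For a given $A$, this happens at no more than $\log_2(4/\eps)+1$ scales. By Lemma~\ref{lem:parts}(ii), these cases contribute $O(L)$.

Now suppose that $A\in\cP_{4t/\eps}$. Let $c_t$ be the number of clusters with diameter in $(\eps t,t/\eps]$. Choose one point in each of these clusters, and add the $n_t$ points of $Z_t$. Every corner at scale $t$ is within distance $2R_t$ of $Z_t$, and $|A|\le t$. Therefore $A$ is contained in the ball of radius $2t/\eps$ around one of the chosen points. By Lemma~\ref{lem:parts}(i), the parts of $\cP_{4t/\eps}$ contained in such a ball weigh at most $6t/\eps$. So these cases contribute at most
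\[
\frac6\eps\sum_t t\,(c_t+n_t).
\]
A cluster $C$ is counted in $c_t$ only if $t<|C|/\eps$, and such scales sum to at most $2|C|/\eps$. Thus $\sum_t t\,c_t\le2L/\eps^2$ by Lemma~\ref{lem:parts}(ii). Lemma~\ref{lem:corners} bounds the remaining term.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:fresh}]
Fix a part $A$, and let $t_1>t_2>\dots$ be the scales of the tracks whose support contains $A$. Apart from the first of these tracks, the one of scale $t_{i+1}$ forms a fresh pair with $A$ only if $A$ is disturbed at some scale in $[t_{i+1},t_i]$. Each scale lies in at most two of these intervals. So $A$ occurs in at most $1+2N(A)$ fresh pairs. The claim follows from Lemmas~\ref{lem:parts}(ii) and~\ref{lem:disturbed}.
\end{proof}

\subsubsection{Undisturbed Scales}\label{sec:undisturbed}

Fix a track $F$, and drop the subscript $F$ from $p,a,r,g,t$. Put
\[
R=R_t\qquad\text{and}\qquad\sigma=5\eps R=t/20000 .
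\]
Recall that $100t\le r<R/5$. We may assume that $F$ passes on at least one part, as otherwise there is nothing to prove. That part meets $B(p,t)$ and is undisturbed at scale $t$. Consequently, $p$ is not a corner at scale $t$, and no cluster with diameter in $(\eps t,t/\eps]$ meets $B(p,R)$.

Let $\cQ$ be the family of parts of $\cP_{t/\eps}$ that meet $B(p,R)$. By the last observation, they all have diameter at most $\eps t$. They thus already belong to $\cP_t$, and $\cQ$ is also the family of parts of $\cP_t$ that meet $B(p,R)$. Lemma~\ref{lem:parts}(i), applied to $\cP_{t/\eps}$, yields
\begin{equation}\label{eq:light}
\mu(\cQ)\le(1+\eps)(2R+2\eps t)\le2R+3\eps R .
\end{equation}

\paragraph{The spine.} Let $e$ and $e'$ be the ends of $J_t(p)$, so that $d(e,e')>(2-\eps)R$. The parts of $\cP_t$ that meet $J_t(p)$ belong to $\cQ$, and their intersection graph is connected. We can therefore choose distinct parts $A_1,\dots,A_m\in\cQ$ and points $z_0=e,z_1,\dots,z_m=e'$ with $z_{l-1},z_l\in A_l$ for all $l$. We call these parts the \emph{spine}, and the other parts of $\cQ$ \emph{stray}. For $i\le j$, let $\ell(i,j)=\sum_{i<l\le j}|A_l|$.

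By~\eqref{eq:light}, we have $\mu(\cQ)<d(e,e')+\sigma$, while $\ell(0,m)\ge d(e,e')$. So \emph{the stray parts weigh less than $\sigma$}. Moreover, $d(e,e')\le\ell(0,i)+d(z_i,z_j)+\ell(j,m)$, which gives the second inequality in
\begin{equation}\label{eq:spine}
d(z_i,z_j)\le\ell(i,j)\le d(z_i,z_j)+\sigma\qquad\text{for all }i\le j .
\end{equation}

By Lemma~\ref{lem:cover}(i), the parts of $\cQ$ that meet $B(a,\sigma)$ weigh at least $\sigma$, so one of them is on the spine. The same holds for $B(p,\sigma)$. Since parts of $\cQ$ have diameter at most $\eps t\le\sigma$, there are indices $k$ and $h$ with
\[
d(a,z_k)\le2\sigma\qquad\text{and}\qquad d(p,z_h)\le2\sigma .
\]
They are distinct because $r>4\sigma$. Reversing the spine if necessary, we assume $k<h$. We call $A_l$ a \emph{forward} part if $l>k$.

Define the \emph{defect} of a forward part $A_l$ as $|A_l|-\bigl(g(z_l)-g(z_{l-1})\bigr)$. This is non-negative because $g$ is $1$-Lipschitz. The defect of a stray part is its diameter, and all other parts of $\cP_t$ have defect $0$.

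\begin{lemma}\label{lem:defect}
Every part of $\cP_t$ that meets $B(p,r/2)$ is forward or stray. The total defect of all parts is at most $6\sigma$.
\end{lemma}
\begin{proof}
Let $y\in A_l$ with $l\le k$. Using~\eqref{eq:spine} twice, we get
\[
d(y,p)\ge d(z_l,z_h)-3\sigma\ge\ell(k,h)-4\sigma\ge d(z_k,z_h)-4\sigma\ge r-8\sigma>r/2 .
\]
This proves the first statement. The defects of the forward parts sum to $\ell(k,m)-g(z_m)+g(z_k)$. Here $g(z_k)\le2\sigma$, and $g(z_m)\ge d(z_k,z_m)-2\sigma\ge\ell(k,m)-3\sigma$. So the forward parts contribute at most $5\sigma$, and the stray parts contribute at most $\sigma$.
\end{proof}

The next lemma shows that the rejection of a point by $F$ is always witnessed by a nearby defect.

\begin{lemma}\label{lem:witness}
Suppose that $F$ passes on a forward part $A$. Then $A$ is contained in a ball of some radius $u>0$ such that the parts of $\cP_t$ contained in this ball have total defect at least $u/20$.
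\end{lemma}
\begin{proof}
Let $A=A_i$ be passed on to the track $F'$, with center $p'$ and scale $t'$. By Lemma~\ref{lem:chain} and Claim~\ref{cl:conflict}, there is an input point $q\in B(p,r/10)$ such that $D=d(p',q)$ satisfies
\[
100t'\le D\le r/5\qquad\text{and}\qquad|g(p')-g(q)|<D/2 .
\]
Since $A\in\cW(F')$, we have $|A|\le t'\le D/100$ and $d(p',z_i)\le2t'\le D/50$.

Consider the parts of $\cP_t$ that meet $B(q,D/10)$. This ball is contained in $B(p,r/2)$, so they are forward or stray by Lemma~\ref{lem:defect}.

We show that each such part $C$ has $|C|\le D/100$. Suppose otherwise. Then $|C|>t'\ge t_{\min}$, so $C$ is a cluster. Let $s$ be the power of two with $|C|\le s<2|C|$. Since $t'<|C|\le\eps t$, this is a scale in $[t',t]$. The diameter of $C$ lies in $(\eps s,s/\eps]$, and the distance from $A$ to $C$ is at most $2D<200s\le2R_s$. So $A$ is disturbed at scale $s$, contradicting that it is passed on to $F'$.

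There are now two cases.
\begin{itemize}
\item Suppose that all parts of $\cP_t$ meeting $B(q,D/10)$ are stray. By Lemma~\ref{lem:cover}(i), their total defect is at least $D/10$. These parts and $A$ are all contained in $B(z_i,2D)$, so we can take $u=2D$.

\item Otherwise, some forward part $A_j$ meets $B(q,D/10)$, and $d(z_j,q)\le0.11D$. Together with $d(z_i,p')\le0.02D$, this gives
\[
d(z_i,z_j)\ge0.87D\qquad\text{and}\qquad|g(z_i)-g(z_j)|\le0.63D .
\]
Consider the parts $A_l$ with $\min(i,j)<l\le\max(i,j)$, and let $u$ be their weight. They are forward parts, and $u\ge0.87D$ by~\eqref{eq:spine}. These parts and $A$ are all contained in $B(z_i,u)$. Their defects telescope to at least $u-0.63D\ge u/4$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:pass}]
Every part that $F$ passes on meets $B(p,t)$, so it is forward or stray. The stray ones weigh less than $\sigma$.

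For each forward one, take the ball given by Lemma~\ref{lem:witness}. Apply Lemma~\ref{lem:cover}(ii) to these balls, and let $u_1,u_2,\dots$ be the radii in the resulting disjoint subfamily. No part is contained in two disjoint balls, so Lemma~\ref{lem:defect} gives
\[
\sum_j u_j\le20\cdot6\sigma=120\sigma .
\]
Each forward part that is passed on lies in one of the enlarged balls. Their radii satisfy $3u_j\le360\sigma\le t/2$. By Lemma~\ref{lem:parts}(i), the parts of $\cP_t$ contained in the $j$th enlarged ball weigh at most $9u_j$. In total, the parts passed on weigh at most $\sigma+1080\sigma<t/2$.
\end{proof}

It remains to combine the two claims. Let $W=\sum_F\mu(\cW(F))$, which is the sum of $|A|$ over all pairs $(F,A)$ with $A\in\cW(F)$. Each such pair is either fresh or arises from an older track passing $A$ on, and a track passes a given part on to at most one track. Claims~\ref{cl:fresh} and~\ref{cl:pass}, together with~\eqref{eq:support}, give
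\[
W\le O(L)+\frac12\sum_F t_F\le O(L)+\frac W2 .
\]
Hence $W=O(L)$, and $\sum_F r_F\le200\sum_F t_F\le200W=O(\OPT)$. With Claim~\ref{cl:cost}, we obtain Theorem~\ref{thm:main} in the following form.

\begin{theorem}
There is an absolute constant $\kappa$ such that \ouralg is $\kappa$-competitive for online TSP by insertion on every metric space.
\end{theorem}

\section{Conclusion and Bounded Space}

An online tour can stay within a constant factor of optimal without ever reordering its points. The logarithmic barrier for online trees disappears as soon as a new point is allowed to subdivide an edge. We close with two questions that our proof leaves open.

The first concerns space. By always using the middle cell of the free range between the two neighbors of a new point, \ouralg becomes an $O(1)$-competitive algorithm for online metric TSP in an array of size $2^n$. The lower bound of~\cite{AzarPV26} shows that a deterministic algorithm needs $n^{1+\Omega(1)}$ cells for a constant ratio, and we do not know whether polynomially many suffice. Since positions on a track never change, cells for its members can be reserved in advance. The difficulty is to reserve room for the tracks that will later be anchored at those members.

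The second concerns the constant. Nearly all of our loss comes from the small value of $\eps$, which appears only in the analysis. It would be interesting to know the true competitive ratio of \ouralg, and the best ratio that any insertion rule can achieve.

\appendix

\section{Example of \ouralg Inserting Points}\label{sec:example}

Consider the Euclidean plane, with $x_1=(0,0)$.
\begin{enumerate}
\item The point $x_2=(100,0)$ opens a track $F$ with anchor $x_1$ and domain $B(x_2,10)$.
\item The points $x_3=(92,0)$ and $x_4=(96,1)$ have positions $92$ and approximately $96.01$ on $F$, and both are accepted. The list is now $x_1,x_3,x_4,x_2$.
\item The point $x_5=(96,6)$ lies in the domain of $F$. Its position differs from that of $x_4$ by less than $0.2$, although $d(x_4,x_5)=5$, so $F$ rejects it. It opens a track $F'$ with anchor $x_4$ and domain $B(x_5,0.5)$. The list becomes $x_1,x_3,x_4,x_5,x_2$.
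\item The point $x_6=(96,5.7)$ is rejected by $F$ for the same reason. It is accepted by $F'$, where its position is $4.7$. The final list is $x_1,x_3,x_4,x_6,x_5,x_2$.
\end{enumerate}

\end{document}
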